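\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools,enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{convention*}{Convention}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\N}{\mathsf{N}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
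\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Polynomial automorphisms without stable models]{Polynomial automorphisms without algebraically stable models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a dominant polynomial self-map of the affine space $\mathbf{A}^d$.
For the complex plane, Favre and Jonsson proved that an iterate of $f$ is algebraically stable on some compactification, and that the degrees of the iterates of $f$ satisfy a linear recurrence.
We show that both statements fail in higher dimension, even for automorphisms.
In characteristic zero and for every $d\geq 11$, we construct a tame automorphism with $\lambda_2<\lambda_1^2$ whose degree sequence satisfies no linear recurrence, whichever birational model and polarization are used.
In particular, none of its iterates has an algebraically stable model.
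This disproves a conjecture of Dang and Favre, in a way that no change of coordinates can repair.

We also obtain:
(1) an asymptotic formula for the pole orders of the iterates of this automorphism along an arbitrary prime divisor;
(2) a cubic automorphism of $\mathbf{A}^4$, in any characteristic, whose ordinary degrees have a generating series with a natural boundary.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The sequence of degrees of the iterates is the basic measure of the complexity of a rational self-map; see Cantat \cite{Cantat18} for a survey of problems about it.
For its order of growth we refer to Dang--Favre \cite{DF21} and to the recent work of Hu \cite{Hu26}.
This article is about its exact structure.

Let $f$ be a dominant rational self-map of a normal projective variety $X$ of dimension $d$, and let $H$ be an ample divisor on $X$.
The \emph{degree sequence} and the \emph{dynamical degrees} of $f$ are
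\[
\deg_H(f^n) \coloneqq (f^n)^*H\cdot H^{d-1},
\qquad
\lambda_k(f) \coloneqq \lim_{n\to\infty}\big((f^n)^*H^k\cdot H^{d-k}\big)^{1/n},
\]
the intersection numbers being computed on the graph of $f^n$.
The $\lambda_k(f)$ are birational invariants (see \cite{Dang20}), but the degree sequence depends on $(X,H)$.
When $X$ is $\bQ$-factorial, $f$ is called \emph{algebraically stable} on $X$ if $(f^n)^*=(f^*)^n$ on the N\'eron--Severi space $\N^1(X)_\bQ$ for all $n\geq1$, a notion which goes back to Forn{\ae}ss and Sibony \cite{FS95}.
By the Cayley--Hamilton theorem, the degree sequence then satisfies a linear recurrence.
The usual way to compute degrees is therefore to look for a birational model on which $f$ becomes algebraically stable.

Diller and Favre \cite{DiF01} showed that such a model exists for every birational map of a surface.
For general rational maps it does not.
Favre \cite{Favre03} found monomial maps which cannot be stabilized, and Hasselblatt and Propp \cite{HP07} used monomial maps to disprove the conjecture of Bellon and Viallet \cite{BV99} that degree sequences satisfy linear recurrences (see also \cite{BK08}).
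Later, Bell, Diller, Jonsson, and Krieger \cite{BDJ20,BDJK24} produced maps with transcendental $\lambda_1$.
These constructions rely on a monomial map whose dominant eigenvalues are nonreal, with argument incommensurable with $\pi$, and such a map has negative exponents.

\subsection{Degree sequences of polynomial maps}
\label{subsec:main}

Polynomial maps have been expected to behave better.
For automorphisms of $\bC^2$, the degrees are governed by the normal forms of Friedland and Milnor \cite{FM89}.
For an arbitrary dominant polynomial self-map of $\bC^2$, Favre and Jonsson \cite{FJ07,FJ11} proved that an iterate is algebraically stable on a compactification with quotient singularities, and that the ordinary degrees $\deg(f^n)$ satisfy a linear recurrence.
In any dimension, Dang and Favre \cite{DF21} proved in characteristic zero that $\deg(f^n)/\lambda_1(f)^n$ converges exponentially fast when $\lambda_2(f)<\lambda_1(f)^2$, and that $\lambda_1(f)$ is then an algebraic number if $f$ is a proper polynomial map.
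In the introduction of that article they conjectured that $\deg(f^n)$ satisfies a linear recurrence for every polynomial map with $\lambda_2(f)<\lambda_1(f)^2$.

Our main result shows that this is false, and that it remains false if one allows iteration, birational conjugation, and any choice of polarization.
We work over an algebraically closed field $\bk$.
A \emph{model} of $\bA^d$ is a normal projective variety together with a birational map to $\bA^d$.
A sequence of complex numbers is \emph{P-recursive} if it satisfies a nontrivial linear recurrence whose coefficients are polynomials in $n$.
This includes linear recurrences with constant coefficients.

\begin{theorem}
\label{thm:A}
Suppose that $\bk$ has characteristic zero, and let $d\geq 11$.
There is a tame automorphism $F$ of $\bA^d$, with integer coefficients, which has the following properties.
\begin{enumerate}[label=\emph{(\arabic*)}, ref=\arabic*]
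\item \label{A1} $\lambda_1(F)$ is a quadratic integer and $\lambda_2(F)<\lambda_1(F)^2$.
\item \label{A2} For every model $X$ of $\bA^d$, every ample divisor $H$ on $X$, and every $q\geq1$, the sequence $(\deg_H(F^{qn}))_{n\geq0}$ is not P-recursive.
\item \label{A3} No iterate $F^q$, $q\geq 1$, is algebraically stable on any $\bQ$-factorial model of $\bA^d$.
\end{enumerate}
\end{theorem}

\begin{remark}
For the maps of \cite{BDJ20,BDJK24}, the transcendence of $\lambda_1$ rules out all stable models at once.
That obstruction is absent here.
Ours lies in the \emph{second} term of the degree sequence, which does depend on the model.
So we have to follow the orbit of every divisorial valuation.
\end{remark}

\subsection{Pole orders along prime divisors}
\label{subsec:poles}

The automorphism is explicit.
Name the coordinates of $\bA^d$
\[
s,\ t,\ s_1,\dots,s_{d-11},\qquad y,\qquad u_0,\dots,u_3,\qquad x_0,\dots,x_3 .
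\]
Put $v_j\coloneqq x_j/x_0$ and $\langle v\rangle\coloneqq v+v^{-1}$, and define
\begin{equation}
\label{eq:P}
\begin{gathered}
P_0\coloneqq x_0^{21}x_2x_3^3(x_1+x_3)(x_0^2+x_1x_3),\\
P_1\coloneqq P_0\,\frac{v_1^{20}v_3}{v_2},\qquad
P_2\coloneqq P_0\,v_1v_2^{20},\qquad
P_3\coloneqq P_0\,\frac{t\,\langle v_1\rangle\langle v_3\rangle^4}{\langle v_1\rangle+\langle v_3\rangle}.
\end{gathered}
\end{equation}
Since $\langle v_1\rangle+\langle v_3\rangle=(x_1+x_3)(x_0^2+x_1x_3)/(x_0x_1x_3)$, each $P_j$ lies in $\bZ[t,x_0,\dots,x_3]$ and is homogeneous of degree $28$ in $x=(x_0,\dots,x_3)$.
Set
\[
M\coloneqq 31d+100,\qquad G\coloneqq t^M+x_0^M+x_1^M+x_2^M+x_3^M,\qquad Q_j\coloneqq GP_j.
\]
With the convention $u_{-1}\coloneqq y$, the map $F$ fixes $s_1,\dots,s_{d-11}$ and is given by
\begin{equation}
\label{eq:F}
\begin{gathered}
s\circ F=t,\qquad t\circ F=s+t^2,\qquad y\circ F=u_3,\\
u_j\circ F=x_j,\qquad x_j\circ F=u_{j-1}+u_j^2Q_j\qquad(0\leq j\leq3).
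\end{gathered}
\end{equation}
Up to a permutation of its components, $F$ is triangular for the order $t,x,u_3,u_2,u_1,u_0,y,s$.
Hence it is a tame automorphism with Jacobian determinant $\pm1$.

Let $D\coloneqq M+28$.
Let $\lambda$ and $\zeta$ be the roots of larger modulus of the equations
\[
\lambda^2=D\lambda+2,\qquad \zeta^2=(20+\ii)\zeta+2.
\]
For a prime divisor $E$ on a model of $\bA^d$, write $\delta_E\coloneqq-\ord_E$ for the order of pole along $E$.

\begin{theorem}
\label{thm:B}
Suppose that $\bk$ has characteristic zero.
There is a positively homogeneous Lipschitz function $\Psi\colon\bC\to\bR$ such that, for every prime divisor $E$ on a model of $\bA^d$, one of the following holds.
\begin{enumerate}[label=\emph{(\arabic*)}, ref=\arabic*]
\item \label{B1} The sequence $\delta_E(P\circ F^n)$ is bounded for every nonzero polynomial $P$.
\item \label{B2} There are $\gamma_E>0$ and $c_E\in\bC$ such that
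\[
\big(\delta_E(x_j\circ F^n)\big)_{0\leq j\leq 3}
=\big(\gamma_E\lambda^n+\Psi(c_E\zeta^n)\big)(1,1,1,1)
+\big(0,\re(c_E\zeta^n),\im(c_E\zeta^n),0\big)+O(5^n).
\]
\end{enumerate}
If $\delta_E(t\circ F^n)$ is not bounded above, then \eqref{B2} holds with $c_E\neq0$.
\end{theorem}

\begin{remark}
The argument of $\zeta$ is incommensurable with $\pi$, and $\Psi$ has infinitely many corners.
Together these destroy every recurrence, provided that $c_E\neq0$ for some divisor of the model.
The last assertion of Theorem~\ref{thm:B} is therefore the main point.
A rotation has a centre, and one would expect to find a model all of whose divisors lie on it.
The polynomial $P_3$ is chosen so that, over $t=\infty$, the centre points in an irrational direction, which no divisor can follow (see Lemma~\ref{lemma:nonzero}).
\end{remark}

\begin{remark}
Some of our ingredients have antecedents.
Blanc and van Santen \cite{BvS22} used compositions of triangular maps and permutations to imitate the degree growth of monomial maps.
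We bound cancellations by the order of a differential form, in the manner of the inequality of Shestakov and Umirbaev \cite{SU04} and its generalizations \cite{Kuroda08,Venereau11}.
As in Brownawell--Masser \cite{BM86}, the bound involves the number of terms of a polynomial rather than its degree.
The expansion in Lemma~\ref{lemma:top-step} is of the kind used by MacLane \cite{MacLane36} for key polynomials.
\end{remark}

\subsection{A cubic automorphism in dimension four}
\label{subsec:cubic}

If one only asks about the ordinary degree in the given coordinates, a much smaller example suffices.

\begin{theorem}
\label{thm:C}
Let $\bk$ have arbitrary characteristic.
The automorphism
\[
f(w,x,y,z)=(y,\ z,\ w+x^2y,\ x+y^2)
\]
of $\bA^4$ satisfies $\lambda_1(f)=2$ and $\lambda_2(f)<4$.
The series $\sum_{n}\deg(f^n)\tau^n$ is meromorphic for $|\tau|<1/\sqrt2$ and has the circle $|\tau|=1/\sqrt2$ as a natural boundary.
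In particular, $\deg(f^n)$ is not P-recursive.
\end{theorem}

\begin{remark}
The sequence $\deg(f^n)$ begins with $1,3,6,10,21,42,82,161$.
On the other hand, the weighted degrees of the components of $f^n$ for the weights $(1,1,2,2)$ form geometric progressions.
So here the failure disappears after a change of compactification, which is what Theorem~\ref{thm:A} excludes for $F$.
\end{remark}

\begin{convention*}
All asymptotic statements refer to $n\to\infty$, and the implied constants may depend on everything except $n$.
A \emph{piecewise linear} function on a real vector space is a continuous function which is linear on each cone of a finite fan.
In particular, it is positively homogeneous.
\end{convention*}

\section{Degrees and weights of polynomial maps}
\label{sec:degrees}

In this section the characteristic is arbitrary.
We begin by writing the degrees of automorphisms on a given model in terms of finitely many divisors.

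\begin{lemma}
\label{lemma:degree-formula}
Let $X$ be a model of $\bA^d$ and $H$ a very ample divisor on $X$.
Write the rational map $\bA^d\dashrightarrow X\hookrightarrow\bP^N$ defined by $|H|$ as $[g_0:\dots:g_N]$, where the $g_i$ are nonzero polynomials without common factor.
Let $\mathcal E$ be the finite set of prime divisors of $X$ which are not strict transforms of prime divisors of $\bA^d$.
Then for every automorphism $f$ of $\bA^d$,
\[
\deg_H(f)=\sum_{E\in\mathcal E}(E\cdot H^{d-1})\,\max_i\delta_E(g_i\circ f).
\]
\end{lemma}
\begin{proof}
The Weil divisor $f^*H$ is linearly equivalent to $\sum_E\max_i\delta_E(g_i\circ f)\,E$, where $E$ runs over all prime divisors of $X$.
As $f$ is an automorphism, the polynomials $g_i\circ f$ have no common factor.
So the coefficient of $E$ vanishes for $E\notin\mathcal E$.
\end{proof}

\begin{definition}
Assign nonnegative real weights to the variables of a polynomial ring.
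The \emph{weight} $\wt P$ of a nonzero polynomial $P$ is the largest weight of a monomial occurring in it.
Its \emph{top form} $P^+$ is the sum of its terms of that weight.
We put $\wt 0=-\infty$.
\end{definition}

The next lemma is our criterion for the inequality $\lambda_2<\lambda_1^2$.

\begin{lemma}
\label{lemma:lambda2}
Give the coordinates $X_1,\dots,X_d$ of $\bA^d$ weights $p_1,\dots,p_d\geq0$.
Let $f=(f_1,\dots,f_d)$ be a dominant polynomial map, let $\Lambda>1$, and let $g=g^+$ be a polynomial of positive weight.
Assume the following.
\begin{enumerate}[label=\emph{(\arabic*)}]
\item If $p_i>0$, then $\wt f_i\leq\Lambda p_i$, and $g$ divides the sum of the terms of $f_i$ of weight $\Lambda p_i$.
\item If $p_i=0$, then $f_i$ involves only variables of weight zero, and $\deg f_i<\Lambda$.
\end{enumerate}
Then $\lambda_2(f)<\Lambda^2$.
\end{lemma}
\begin{proof}
If $p_i>0$, write $f_i=gR_i+S_i$, where $gR_i$ is the part of weight $\Lambda p_i$.
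If $p_i=0$, put $R_i=0$ and $S_i=f_i$.
Choose $0<\epsilon<1$ such that $\epsilon p_i<\wt g$ for all $i$, such that $\wt S_i<(\Lambda-\epsilon)p_i$ when $p_i>0$, and such that $\deg S_i<\Lambda-\epsilon$ when $p_i=0$.
Fix $\Lambda'>\Lambda$.
We replace the weights by nearby positive rational numbers, using the same small number for all the zero weights.
For the new weights, with $e\coloneqq\wt g$, we have
\begin{equation}
\label{eq:weights}
e\geq\epsilon p_i,\qquad \wt R_i\leq\Lambda'p_i-e,\qquad \wt S_i\leq(\Lambda'-\epsilon)p_i\qquad\text{for all } i.
\end{equation}

Fix $n$ and take a general plane in $\bA^d$.
On a smooth projective surface birational to this plane, define for $0\leq m\leq n$ the $\bQ$-divisors
\[
H_m\coloneqq\sum_C\max_i\Big\{0,\frac{\delta_C(X_i\circ f^m)}{p_i}\Big\}\,C,
\qquad
N_m\coloneqq\sum_C\max\Big\{0,\frac{\delta_C(g\circ f^m)}{e}\Big\}\,C,
\]
where $C$ runs over the irreducible curves.
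Define $L_m$ like $H_m$, but with all weights equal to $1$.
After enough blowups, each of these divisors has a base point free multiple, and each $g\circ f^m$ is a morphism to $\bP^1$.
So they are all nef, and $N_m^2=0$.
We have $N_m\leq H_m$.
By \eqref{eq:weights} and the ultrametric inequality,
\[
H_{m+1}\leq\Lambda'H_m-\epsilon(H_m-N_m)=(\Lambda'-\epsilon)H_m+\epsilon N_m .
\]
Self-intersection is monotone on nef divisors, and hence
\[
H_{m+1}^2\leq\big((\Lambda'-\epsilon)^2+2\epsilon(\Lambda'-\epsilon)\big)H_m^2=(\Lambda'^2-\epsilon^2)H_m^2 .
\]
Now $(\min p_i)H_m\leq L_m\leq(\max p_i)H_m$ and $L_0^2=1$, while $L_n^2$ is the intersection number on $\bP^d$ which defines $\lambda_2(f)$.
It follows that $\lambda_2(f)\leq\Lambda'^2-\epsilon^2$.
Let $\Lambda'$ tend to $\Lambda$.
\end{proof}

We shall also need to know how top forms change under a triangular substitution.

\begin{lemma}
\label{lemma:top-step}
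Let $S$ be a weighted polynomial ring, and let $X,Y,Z$ be further weighted variables with $\wt Z<\wt X$.
Let $0\neq Q\in S$ satisfy $\wt(Y^2Q)=\wt X$.
For $0\neq P\in S[X,Y]$, put $\widetilde P\coloneqq P(Z+Y^2Q,Y)\in S[Y,Z]$.
Then
\[
\deg_Z\widetilde P^{\,+}\leq\tfrac12\deg_YP^+ .
\]
\end{lemma}
\begin{proof}
Expand $P=\sum_kc_k(X-Y^2Q)^k$ with $c_k\in S[Y]$, so that $\widetilde P=\sum_kc_kZ^k$.
Let $I$ be the set of $k$ which maximize $\wt c_k+k\wt X$, and let $k_0\coloneqq\min I$.
Then $P^+=\sum_{k\in I}c_k^+(X-Y^2Q^+)^k$, as this sum is nonzero.
So $(X-Y^2Q^+)^{k_0}$ divides $P^+$, which gives $\deg_YP^+\geq2k_0$.
For $k>k_0$ we have $\wt c_k+k\wt Z<\wt c_{k_0}+k_0\wt Z$, because $\wt Z<\wt X$.
Thus $\deg_Z\widetilde P^{\,+}\leq k_0$.
\end{proof}

We have not tried to minimize the dimension in Theorem~\ref{thm:A}, and the next section uses characteristic zero in an essential way.
So the following is left open.

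\begin{question}
What is the least dimension of a polynomial automorphism without an algebraically stable model?
Does Theorem~\ref{thm:A} hold in positive characteristic?
\end{question}

\section{Orbits of divisorial valuations: Proof of Theorem \ref{thm:B}}
\label{sec:valuations}

In this section $\bk$ has characteristic zero.
We fix a prime divisor $E$ on a model of $\bA^d$ and write $\delta\coloneqq\delta_E$.
We first show that cancellations along $E$ are bounded whenever the pole orders are not.
This reduces the problem to a piecewise linear recursion with bounded errors, which we then solve.

Let $R$ be the coordinate ring of $\bA^d$, and let $R_0\coloneqq\bk[s,t,s_1,\dots,s_{d-11}]$.
Pullback by $F$ restricts to an automorphism of $R_0$.
For a rational function or a rational differential form $g$, we write $g^{(n)}\coloneqq(F^n)^*g$.
Thus $u_j^{(n)}=x_j^{(n-1)}$ and $y^{(n)}=x_3^{(n-2)}$ for $n\geq2$.

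At the generic point of $E$, the $k$-forms with logarithmic poles along $E$ form a free module over a discrete valuation ring.
For a rational $k$-form $\alpha$, let $\delta(\alpha)$ be its order of pole with respect to this module.
We put $\delta(0)=-\infty$.
Then $\delta$ is ultrametric, and for functions $g\neq0$ and forms $\alpha,\beta$ we have
\begin{equation}
\label{eq:forms}
\delta(g\alpha)=\delta(g)+\delta(\alpha),\qquad
\delta(\alpha\wedge\beta)\leq\delta(\alpha)+\delta(\beta),\qquad
\delta(\dd g)\leq\delta(g).
\end{equation}
Let $\sigma$ be the wedge product of the differentials of all $d$ coordinates, and let $\eta$ be that of the generators of $R_0$.
Both are invariant under $F$ up to sign.
Define
\begin{gather*}
\Omega\coloneqq\eta\wedge\bigwedge_{j=0}^3\dlog u_j\wedge\bigwedge_{j=0}^3\dlog x_j,
\qquad
A_n\coloneqq\delta(\eta)-\delta(\Omega^{(n)}),\\
B_n\coloneqq\max\big\{1,\ |\delta(\sigma)|,\ |\delta(\eta)|,\ \delta(X^{(m)}) : X\text{ a coordinate},\ 0\leq m\leq n\big\}.
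\end{gather*}

\begin{lemma}
\label{lemma:rough}
The following estimates hold.
\begin{enumerate}[label=\emph{(\arabic*)}, ref=\arabic*]
\item \label{rough1} $0\leq A_n\leq11B_n$.
\item \label{rough2} $|\delta(P^{(n)})|\leq d\,(\deg P)\,B_n$ for every nonzero $P\in R$.
\item \label{rough3} $|\delta(P^{(n)})|=O(2^n)$ for every nonzero $P\in R_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:forms} we have $\delta(\dlog g)\leq0$, so $A_n\geq0$.
Pull back the identity $\sigma=\pm\prod_ju_jx_j\cdot\Omega\wedge\dd y$ by $F^n$.
This gives $\delta(\sigma)\leq\delta(\Omega^{(n)})+9B_n$, and \eqref{rough1} follows.

The upper bound for $\delta(P^{(n)})$ in \eqref{rough2} is clear.
If $X$ is a coordinate, then $(\partial P/\partial X)\,\sigma$ is, up to sign, the wedge product of $\dd P$ with the differentials of the other $d-1$ coordinates.
Hence
\[
\delta\big((\partial P/\partial X)^{(n)}\big)\leq\delta(P^{(n)})+dB_n .
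\]
Some derivative of $P$ of order $\deg P$ is a nonzero constant, which gives the lower bound.

For \eqref{rough3}, use the same argument with $\eta$ in place of $\sigma$.
The pullbacks under $F^n$ of the generators of $R_0$ have degree at most $2^n$, so their pole orders are at most a constant times $2^n$.
\end{proof}

\begin{lemma}
\label{lemma:cancellation}
Let $P=T_1+\dots+T_N$, where the $T_k$ are distinct Laurent monomials in $u_0,\dots,u_3,x_0,\dots,x_3$ multiplied by nonzero elements of $R_0$.
Then
\[
\max_k\delta(T_k^{(n)})-(N-1)A_n\leq\delta(P^{(n)})\leq\max_k\delta(T_k^{(n)}).
\]
\end{lemma}
\begin{proof}
Let $X$ be one of the eight variables, and put $\partial\coloneqq X\,\partial/\partial X$.
Let $g$ be a rational function not involving $y$.
Then $(\partial g)\,\Omega$ is obtained from $\Omega$ by replacing the factor $\dlog X$ with $\dd g$.
By \eqref{eq:forms},
\[
\delta((\partial g)^{(n)})+\delta(\Omega^{(n)})\leq\delta(\eta)+\delta(g^{(n)}).
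\]
Since $A_n\geq0$, an operator $\partial-a$ with $a\in\bZ$ raises $\delta(g^{(n)})$ by at most $A_n$.
For $l\neq k$, some such operator kills $T_l$ and multiplies $T_k$ by a nonzero integer.
A product of $N-1$ of them therefore sends $P$ to a nonzero integer multiple of $T_k$.
This proves the lower bound, and the upper bound is trivial.
\end{proof}

We say that $E$ \emph{escapes} if the nondecreasing sequence $(B_n)$ is not constant.

\begin{proposition}
\label{prop:escape}
Suppose that $E$ escapes.
Then for all large $n$ we have $A_{n+1}=A_n$ and $B_{n+1}\geq56B_n$, the number $B_n$ is the pole order of $t^{(n)}$ or of some $x_j^{(n)}$, and
\begin{equation}
\label{eq:recursion}
\delta(x_j^{(n+1)})=2\delta(x_j^{(n-1)})+\delta(G^{(n)})+\delta(P_j^{(n)})\qquad(0\leq j\leq3).
\end{equation}
\end{proposition}
\begin{proof}
Take $n\geq1$ with $B_n>B_{n-1}$.
Apart from $t^{(n)}$ and the $x_j^{(n)}$, all components of $F^n$ are components of $F^{n-1}$.
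So $B_n$ is the pole order of one of these five functions.
The polynomial $G$ has only five terms, so Lemmas~\ref{lemma:cancellation} and \ref{lemma:rough}\,\eqref{rough1} give $\delta(G^{(n)})\geq(M-44)B_n$.
As $\deg(u_j^2P_j)\leq31$, Lemma~\ref{lemma:rough}\,\eqref{rough2} now yields
\[
\delta\big((u_j^2Q_j)^{(n)}\big)\geq(M-44-31d)B_n=56B_n .
\]
Therefore
\[
x_j^{(n+1)}=(u_j^2Q_j)^{(n)}(1+\epsilon_j)\qquad\text{with}\quad\delta(\epsilon_j)\leq-55B_n .
\]
This proves \eqref{eq:recursion} and $B_{n+1}\geq56B_n$.

Next, we have
\[
\Omega^{(n+1)}=\pm\,\eta\wedge\bigwedge_j\dlog x_j^{(n)}\wedge\bigwedge_j\Big(2\dlog u_j^{(n)}+\dlog Q_j^{(n)}+\frac{\dd\epsilon_j}{1+\epsilon_j}\Big).
\]
The forms $\dlog Q_j^{(n)}$ contribute nothing, because $Q_j\in R_0[x]$.
So $\Omega^{(n+1)}=\pm16\,\Omega^{(n)}+\alpha$, where
\[
\delta(\alpha)\leq\delta(\eta)-55B_n<\delta(\eta)-A_n=\delta(\Omega^{(n)}).
\]
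Thus $A_{n+1}=A_n$.
Since $B_{n+1}>B_n$, the argument applies again with $n+1$ in place of $n$.
\end{proof}

For the next two lemmas we assume that $E$ escapes.
The sequence $A_n$ is then bounded, so the error in Lemma~\ref{lemma:cancellation} is $O(1)$ for each fixed $P$.
Put
\[
a_n\coloneqq\delta(t^{(n)}),\qquad
\omega_n\coloneqq\delta(v_1^{(n)})+\ii\,\delta(v_2^{(n)})\in\bZ[\ii],\qquad
h_n\coloneqq\delta(v_3^{(n)})\in\bZ,
\]
and let $\kappa\coloneqq20+\ii$.
Subtract the case $j=0$ of \eqref{eq:recursion} from the other three.
Using \eqref{eq:P}, we obtain for large $n$
\begin{align}
\omega_{n+1}&=\kappa\omega_n+2\omega_{n-1}+h_n,\label{eq:omega}\\
h_{n+1}&=3|h_n|+\min\{|h_n|,|\re\omega_n|\}+2h_{n-1}+a_n+O(1).\label{eq:h}
\end{align}
For \eqref{eq:h} we have applied Lemma~\ref{lemma:cancellation} to $\langle v_1\rangle$, $\langle v_3\rangle$, and $\langle v_1\rangle+\langle v_3\rangle$.
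If
\begin{equation}
\label{eq:no-tie}
0<|\re\omega_n|<|h_n|,
\end{equation}
then each of these three Laurent polynomials has a unique term of maximal pole order at time $n$.
In that case \emph{the error term in \eqref{eq:h} is zero}.

We record some properties of $\zeta$.
Let $\zeta'\coloneqq-2/\zeta$ be the other root of $X^2-\kappa X-2$.
From $|\zeta|\geq|\kappa|/2>10$ we get $|\zeta-\kappa|=|\zeta'|<1/5$.
Hence
\[
19<|\zeta|<21\qquad\text{and}\qquad 0<\vartheta\coloneqq\arg\zeta<\pi/30 .
\]
The number $e^{2\ii\vartheta}=\zeta/\bar\zeta$ has degree at most $8$ over $\bQ$, and a root of unity of degree at most $8$ has order at most $30$.
It follows that \emph{$\vartheta/\pi$ is irrational}.

\begin{lemma}
\label{lemma:omega}
We have $h_n=O(5^n)$, and $\omega_n=c_E\zeta^n+O(5^n)$ for some $c_E\in\bC$.
\end{lemma}
\begin{proof}
By \eqref{eq:h} and Lemma~\ref{lemma:rough}\,\eqref{rough3}, we have $|h_{n+1}|\leq4|h_n|+2|h_{n-1}|+O(2^n)$.
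This gives the first assertion, since $4\cdot5+2<5^2$.
The second follows from \eqref{eq:omega} and Lemma~\ref{lemma:linear}.
\end{proof}

\begin{lemma}
\label{lemma:nonzero}
If $(a_n)$ is not bounded above, then $c_E\neq0$.
\end{lemma}
\begin{proof}
We have $t^{(n+1)}=t^{(n-1)}+(t^{(n)})^2$, and $a_n>\max\{0,a_{n-1}\}$ for some $n\geq 1$.
From then on $a_{n+1}=2a_n>0$.
By \eqref{eq:h}, we have $h_{n+1}\geq2h_{n-1}+a_n-O(1)$.
Dividing by $2^{(n+1)/2}$, we see that $h_n/2^{n/2}\to+\infty$.
So $h_n>0$ and $h_{n+1}\geq3h_n$ for large $n$.
In particular, $a_n=o(h_n)$, and \eqref{eq:h} gives
\begin{equation}
\label{eq:ratio}
3h_n\leq h_{n+1}\leq5h_n\qquad\text{for large } n.
\end{equation}

Suppose that $c_E=0$.
We first show that the recursion is eventually linear.
The sequence $\xi_n\coloneqq\omega_n-\zeta'\omega_{n-1}$ is $O(5^n)$ and satisfies $\xi_{n+1}=\zeta\xi_n+h_n$.
Hence
\[
\xi_n=-\sum_{k\geq0}\zeta^{-k-1}h_{n+k}=O(h_n)
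\]
by \eqref{eq:ratio}.
Since $|\zeta'|<1$ and $h_n$ is eventually increasing, the number $\ell\coloneqq\limsup|\omega_n|/h_n$ is finite.
From \eqref{eq:omega} and \eqref{eq:ratio} we get
\[
\limsup_{n\to\infty}\Big|1+\frac{\kappa\omega_n}{h_n}\Big|
=\limsup_{n\to\infty}\frac{|\omega_{n+1}-2\omega_{n-1}|}{h_n}\leq6\ell .
\]
Thus $20\ell\leq1+6\ell$, that is, $\ell\leq1/14$.
It follows that, for large $n$, the number $-\kappa\omega_n/h_n$ lies in the disc of radius $1/2$ around $1$.
Then $-\omega_n/h_n$ has modulus less than $1$, and its argument is at most $\pi/6+\arg\kappa<\pi/2$ in absolute value.
So $0<-\re\omega_n<h_n$, and \eqref{eq:no-tie} holds.
The column vector $z_n\coloneqq(\re\omega_n,\im\omega_n,h_n)^{\mathsf T}$ therefore satisfies, exactly and for all large $n$,
\[
z_{n+1}=Wz_n+2z_{n-1}+\begin{pmatrix}0\\0\\a_n\end{pmatrix},
\qquad
W\coloneqq\begin{pmatrix}20&-1&1\\1&20&0\\-1&0&3\end{pmatrix}.
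\]

Consequently, a tail of the integer sequence $(h_n)$ satisfies the linear recurrence with characteristic polynomial
\[
(X-2)\det\big((X^2-2)\,\mathrm I_3-XW\big),
\]
which is monic with integer coefficients.
Let $\beta$ be a root of largest modulus of the minimal polynomial of this tail.
That polynomial has rational coefficients.
By \eqref{eq:ratio}, the algebraic integer $\beta$ has $3\leq|\beta|\leq5$, and all its conjugates have modulus at most $5$.
Moreover, $\beta-2/\beta$ is an eigenvalue of $W$.

The characteristic polynomial of $W-20\,\mathrm I_3$ is $U^3+17U^2+2U+17$.
It has no rational root, so it is irreducible.
It has a real root between $-17$ and $-16$.
Its other two roots have sum in $(-1,0)$ and product in $(1,17/16)$, so they are nonreal and of modulus less than $2$.
Thus the eigenvalues of $W$ are conjugate cubic numbers, two of which have modulus greater than $18$.
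For two thirds of the conjugates $\beta'$ of $\beta$ we therefore have $|\beta'-2/\beta'|>18$.
As $|\beta'|\leq5$, this forces $|\beta'|<2/13$.
The norm of $\beta$ then has absolute value at most
\[
\big(5\cdot(2/13)^2\big)^{[\bQ(\beta):\bQ]/3}<1,
\]
which is impossible for a nonzero algebraic integer.
\end{proof}

We now define $\Psi$.
For $\omega\in\bC$, put
\begin{equation}
\label{eq:J}
J(\omega)\coloneqq M\max\{0,\re\omega,\im\omega\}+\max_{\alpha}(\alpha_1\re\omega+\alpha_2\im\omega),
\end{equation}
where $\alpha=(\alpha_0,\dots,\alpha_3)$ runs over the exponents of the monomials of $P_0$.
The function $J$ is piecewise linear and convex, and it is not linear.
Let $\lambda'\coloneqq-2/\lambda$, and set
\begin{equation}
\label{eq:Psi}
\Psi(\omega)\coloneqq\sum_{k\in\bZ}\Gamma_k\,J(\zeta^k\omega),
\qquad
\Gamma_k\coloneqq\frac{-1}{\lambda-\lambda'}\cdot
\begin{cases}\lambda^{-k},&k\geq0,\\ (\lambda')^{-k},&k\leq0.\end{cases}
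\end{equation}
Since $|\lambda'|<1<|\zeta|<\lambda$, we have $\sum_k|\Gamma_k||\zeta|^k<\infty$.
So $\Psi$ is Lipschitz and positively homogeneous.
The number $\Gamma_{k-1}-D\Gamma_k-2\Gamma_{k+1}$ equals $1$ for $k=0$ and vanishes otherwise.
Hence
\begin{equation}
\label{eq:Psi-eq}
\Psi(\zeta\omega)-D\Psi(\omega)-2\Psi(\omega/\zeta)=J(\omega).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:B}]
If $E$ does not escape, then \eqref{B1} holds by Lemma~\ref{lemma:rough}\,\eqref{rough2}.
Suppose that $E$ escapes, and put $e_n\coloneqq\delta(x_0^{(n)})$.
By Proposition~\ref{prop:escape}, $B_n$ grows at least like $56^n$, whereas $a_n=O(2^n)$.
So $B_n=\max_j\delta(x_j^{(n)})>a_n$ for large $n$.
Applying Lemma~\ref{lemma:cancellation} to $G$ and $P_0$, and then Lemma~\ref{lemma:omega}, we can rewrite the case $j=0$ of \eqref{eq:recursion} as
\[
e_{n+1}=De_n+2e_{n-1}+J(c_E\zeta^n)+O(5^n).
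\]
By \eqref{eq:Psi-eq}, Lemma~\ref{lemma:linear} applies to the sequence $e_n-\Psi(c_E\zeta^n)$.
It gives a real number $\gamma_E$ such that
\[
e_n=\gamma_E\lambda^n+\Psi(c_E\zeta^n)+O(5^n).
\]
We have $B_n=\gamma_E\lambda^n+O(|\zeta|^n)$ and $|\zeta|<56$, so $\gamma_E>0$.
Together with Lemma~\ref{lemma:omega}, this proves \eqref{B2}.
Finally, if $(a_n)$ is not bounded above, then $E$ escapes, and $c_E\neq0$ by Lemma~\ref{lemma:nonzero}.
\end{proof}

\section{Proofs of Theorems \ref{thm:A} and \ref{thm:C}}
\label{sec:proofs}

Theorem~\ref{thm:B} concerns the coordinates, whereas Lemma~\ref{lemma:degree-formula} involves arbitrary polynomials.
To pass from one to the other, give the generators of $R_0$ weight zero and put
\begin{equation}
\label{eq:eigenweights}
\wt x_j=1,\qquad\wt u_j=\lambda^{-1},\qquad\wt y=\lambda^{-2}.
\end{equation}
Then $\wt(u_j^2Q_j)=2/\lambda+D=\lambda$.
Note that $\lambda$ is irrational, as $D^2<D^2+8<(D+1)^2$.

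\begin{lemma}
\label{lemma:no-y}
For every nonzero $P\in R$ and all large $m$, the top form $(P^{(m)})^+$ does not involve $y$.
\end{lemma}
\begin{proof}
We compute $P\circ F$ in five steps.
First apply $F^*$ to the coefficients in $R_0$, and rename the variables $(y,u_j,x_j)$ as $(u_3,x_j,x_j')$, where the $x'_j$ are new variables of weight $\lambda$.
This multiplies all weights by $\lambda$, so it respects top forms.
Then substitute $x_j'=u_{j-1}+u_j^2Q_j$ for $j=3,2,1,0$, in this order.
Each of these four substitutions is of the kind considered in Lemma~\ref{lemma:top-step}, with $(X,Y,Z)=(x_j',u_j,u_{j-1})$.
Hence
\[
\deg_y(P\circ F)^+\leq\tfrac1{16}\deg_yP^+ ,
\]
and the lemma follows by iteration.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $F$ be the automorphism \eqref{eq:F}.
We begin with \eqref{A2}.
Replacing $H$ by a multiple, we may assume that it is very ample.
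Let $g_0,\dots,g_N$ and $\mathcal E$ be as in Lemma~\ref{lemma:degree-formula}, and let $\mathcal E'\subseteq\mathcal E$ be the set of escaping divisors.

We claim that $c_E\neq0$ for some $E\in\mathcal E'$.
The polynomials $t^{(n)}$ have degree $2^n$, so they are linearly independent.
Their poles on $X$ lie in $\mathcal E$.
As $X$ is normal and projective, the rational functions with bounded poles along $\mathcal E$ and no other poles form a finite-dimensional space.
So $\delta_E(t^{(n)})$ is not bounded above for some $E\in\mathcal E$, and the claim follows from Theorem~\ref{thm:B}.

By Lemma~\ref{lemma:no-y}, we can fix $m$ such that none of the top forms $(g_i^{(m)})^+$ involves $y$.
Let $b\coloneqq\max_i\wt g_i^{(m)}$.
The $g_i^{(m)}$ define a birational map onto $X$, so they do not all lie in $R_0$.
Hence $b>0$.
Let $\mathcal M$ be the set of monomials $u^\alpha x^\beta$ which occur, with a nonzero coefficient in $R_0$, in one of the top forms of weight $b$.
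As $\lambda$ is irrational, the pair $(b_1,b_2)\coloneqq(|\alpha|,|\beta|)$ is the same for all of them, and $b=b_1/\lambda+b_2$.

Let $E\in\mathcal E'$.
If $S$ is a monomial in $y,u,x$ multiplied by a nonzero element of $R_0$, then Theorem~\ref{thm:B} and Lemma~\ref{lemma:rough}\,\eqref{rough3} give
\[
\delta_E(S^{(n)})=(\wt S)\,\gamma_E\lambda^n+O(|\zeta|^n).
\]
By Lemma~\ref{lemma:cancellation} and Proposition~\ref{prop:escape}, the cancellation within each top form is bounded.
So terms of weight less than $b$ play no role for large $n$, and
\begin{align*}
\max_i\delta_E(g_i^{(m+n)})
&=\max_{u^\alpha x^\beta\in\mathcal M}\ \sum_{j=0}^3\Big(\alpha_j\delta_E(x_j^{(n-1)})+\beta_j\delta_E(x_j^{(n)})\Big)+O(2^n)\\
&=b\gamma_E\lambda^n+b_1\Psi(c_E\zeta^{n-1})+b_2\Psi(c_E\zeta^n)+\Pi(c_E\zeta^n)+O(5^n).
\end{align*}
Here $\Pi$ is the piecewise linear function
\[
\Pi(\omega)\coloneqq\max_{u^\alpha x^\beta\in\mathcal M}\big(\alpha_1\re(\omega/\zeta)+\alpha_2\im(\omega/\zeta)+\beta_1\re\omega+\beta_2\im\omega\big).
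\]
The divisors in $\mathcal E\setminus\mathcal E'$ make a bounded contribution to the degree.
Define
\begin{gather*}
J_X(\omega)\coloneqq\sum_{E\in\mathcal E'}(E\cdot H^{d-1})J(c_E\omega),\qquad
\Pi_X(\omega)\coloneqq\sum_{E\in\mathcal E'}(E\cdot H^{d-1})\Pi(c_E\omega),\\
T(\varphi)\coloneqq\Pi_X(e^{\ii\varphi})+\sum_{k\in\bZ}(b_1\Gamma_{k+1}+b_2\Gamma_k)\,J_X(\zeta^ke^{\ii\varphi}).
\end{gather*}
Lemma~\ref{lemma:degree-formula} and \eqref{eq:Psi} now give a constant $C>0$ such that
\begin{equation}
\label{eq:expansion}
\deg_H(F^{m+n})=C\lambda^n+|\zeta|^n\,T(n\vartheta)+O(5^n).
\end{equation}

The function $J_X$ is a sum of convex functions, and by the claim at least one of them is not linear.
So $J_X$ is convex and not linear.
Also, $b_1\Gamma_{k+1}+b_2\Gamma_k<0$ for $k\geq0$.
By Proposition~\ref{prop:corners}, $T$ has infinitely many nonzero Fourier coefficients.
The same is true of the function $\varphi\mapsto|\zeta|^{-m}T(\varphi-m\vartheta)$.
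Apply Proposition~\ref{prop:singularities} to this function and to the sequence $\deg_H(F^{qn})$, with $\Lambda=\lambda^q$, $\rho=|\zeta|^q$, and $\theta=q\vartheta$.
This proves \eqref{A2}.

If $F^q$ were algebraically stable on a $\bQ$-factorial model $X$, then the sequence
\[
\deg_H(F^{qn})=((F^q)^*)^nH\cdot H^{d-1}
\]
would satisfy the recurrence given by the characteristic polynomial of $(F^q)^*$ on $\N^1(X)_\bQ$.
So \eqref{A3} follows from \eqref{A2}.

It remains to prove \eqref{A1}.
By \eqref{eq:expansion}, $\lambda_1(F)=\lambda$, which is a quadratic integer.
We apply Lemma~\ref{lemma:lambda2} to $F^2$, with $\Lambda=\lambda^2$ and $g=G^+=\sum_jx_j^M$.
We use the weights \eqref{eq:eigenweights}, except that $y$ now gets the weight $\lambda^{-1}$.
The hypotheses are checked as follows.
\begin{itemize}
\item The component $u_j^{(2)}=x_j^{(1)}$ has weight $\lambda=\Lambda\wt u_j$ and top form $u_j^2gP_j$.
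\item The component $x_j^{(2)}$ has weight $2+D\lambda=\Lambda\wt x_j$.
Its top form is $x_j^2$ times a form of degree $D$, with coefficients in $R_0$, evaluated at the top forms of the $x_l^{(1)}$.
So it is divisible by $g$.
\item The component $y^{(2)}=x_3$ has weight $1<\Lambda\wt y$.
\item The remaining components lie in $R_0$ and have degree at most $4<\Lambda$.
\end{itemize}
Therefore $\lambda_2(F)^2=\lambda_2(F^2)<\lambda^4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $W_n,X_n,Y_n,Z_n$ be the degrees of the four components of $f^n$.
We claim that
\[
W_n\leq Y_n,\qquad X_n<2Y_n,\qquad X_n\leq Z_n\leq2Y_n .
\]
These inequalities hold for $n=0$.
If they hold for $n$, then in each of $w+x^2y$ and $x+y^2$ the second term has the strictly larger degree after composition with $f^n$.
So
\[
W_{n+1}=Y_n,\qquad X_{n+1}=Z_n,\qquad Y_{n+1}=2X_n+Y_n,\qquad Z_{n+1}=2Y_n,
\]
and the inequalities follow for $n+1$.
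In particular,
\[
\deg(f^n)=\max\{Y_n,Z_n\}=\tfrac12(Y_n+Z_n)+\tfrac12|Y_n-Z_n| .
\]

The recursion for $(X_n,Y_n,Z_n)$ has a nonnegative matrix with eigenvalues $2$, $\xi$, and $\bar\xi$, where $\xi=(-1+\ii\sqrt7)/2=\sqrt2\,e^{\ii\theta}$.
The eigenvector $(1,2,2)$ for the eigenvalue $2$ is positive, so $\lambda_1(f)=2$.
The number $\xi/\bar\xi=(-3-\ii\sqrt7)/4$ is not an algebraic integer, so $\theta/\pi$ is irrational.
The first three values of $Y_n-Z_n$ are $0,1,-1$.
Hence
\[
Y_n-Z_n=\frac{\xi^n-\bar\xi^n}{\xi-\bar\xi}=\frac{2}{\sqrt7}\,2^{n/2}\sin n\theta .
\]
It follows that, for some real constants $C>0$, $C_1$, and $C_2$,
\[
\deg(f^n)=C\,2^n+2^{n/2}\,T(n\theta),\qquad
T(\varphi)=\frac{|\sin\varphi|}{\sqrt7}+C_1\cos\varphi+C_2\sin\varphi .
\]
The Fourier coefficient of index $2k$ of $|\sin\varphi|$ is $2/(\pi(1-4k^2))\neq0$.
By Proposition~\ref{prop:singularities}, the generating series is singular at all the points $e^{-2\ii k\theta}/\sqrt2$, and these are dense in the circle $|\tau|=1/\sqrt2$.

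Finally, for the weights $(1,1,2,2)$, the components of $f^2$ have weights $4,4,8,8$ and top forms $x^2y$, $y^2$, $x^2yz^2$, $x^4y^2$.
Lemma~\ref{lemma:lambda2}, with $\Lambda=4$ and $g=y$, gives $\lambda_2(f)^2<16$.
\end{proof}

\appendix

\section{Sequences with a quasi-periodic second term}

We collect here the three elementary facts about sequences which were used above.

\begin{lemma}
\label{lemma:linear}
Let $\alpha,\beta\in\bC$ with $|\beta|<5<|\alpha|$.
If $r_{n+1}-(\alpha+\beta)r_n+\alpha\beta r_{n-1}=O(5^n)$, then $r_n=c\alpha^n+O(5^n)$ for some $c\in\bC$.
\end{lemma}
\begin{proof}
The sequence $\xi_n\coloneqq r_n-\beta r_{n-1}$ satisfies $\xi_{n+1}=\alpha\xi_n+O(5^n)$.
So $\xi_n/\alpha^n$ converges to some $c'$, and $\xi_n=c'\alpha^n+O(5^n)$.
Put $c\coloneqq c'\alpha/(\alpha-\beta)$ and $r'_n\coloneqq r_n-c\alpha^n$.
Then $r'_n=\beta r'_{n-1}+O(5^n)$, and hence $r'_n=O(5^n)$.
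\end{proof}

The method of the next proof goes back to Hecke \cite{Hecke22}.

\begin{proposition}
\label{prop:singularities}
Let $T$ be a continuous $2\pi$-periodic function with Fourier coefficients $\widehat T(k)$.
Let $\theta/\pi$ be irrational and $\Lambda>\rho>0$.
Suppose that
\[
d_n=C\Lambda^n+\rho^n\,T(n\theta)+o(\rho^n).
\]
Then $\Phi(\tau)\coloneqq\sum_n(d_n-C\Lambda^n)\tau^n$ is holomorphic for $|\tau|<1/\rho$, and it is singular at $e^{-\ii k\theta}/\rho$ whenever $\widehat T(k)\neq0$.
If there are infinitely many such $k$, then $(d_n)$ is not P-recursive.
\end{proposition}
\begin{proof}
The first assertion is clear.
By Weyl's equidistribution theorem, the Ces\`aro means of $T(n\theta)e^{-\ii kn\theta}$ tend to $\widehat T(k)$, and hence so do the Abel means.
Therefore
\[
\lim_{r\to1^-}(1-r)\,\Phi(re^{-\ii k\theta}/\rho)=\widehat T(k),
\]
which gives the singularities.
The generating series of a P-recursive sequence satisfies a nontrivial linear differential equation with polynomial coefficients \cite{Stanley80}.
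So it can have only finitely many singularities on the circle $|\tau|=1/\rho$.
\end{proof}

\begin{proposition}
\label{prop:corners}
Let $\Pi,J\colon\bC\to\bR$ be piecewise linear, with $J$ convex and not linear.
Let $\zeta=\rho e^{\ii\theta}$, where $\rho>0$ and $\theta/\pi$ is irrational.
Let $(\mu_k)_{k\in\bZ}$ be real numbers such that $\sum_k|\mu_k|\rho^k<\infty$ and $\mu_k<0$ for $k\geq0$.
Then
\[
T(\varphi)\coloneqq\Pi(e^{\ii\varphi})+\sum_{k\in\bZ}\mu_kJ(\zeta^ke^{\ii\varphi})
\]
is a continuous function with infinitely many nonzero Fourier coefficients.
\end{proposition}
\begin{proof}
The series converges uniformly, so $T$ is continuous.
It suffices to find a point at which $T$ is not differentiable.
For a function $U$ on $\bR/2\pi\bZ$, let $[U](\varphi)$ denote its right derivative minus its left derivative at $\varphi$.
Put $U(\varphi)\coloneqq J(e^{\ii\varphi})$ and $V(\varphi)\coloneqq\Pi(e^{\ii\varphi})$.
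Since $J$ is convex and not linear, $[U]$ is nonnegative and its support is finite and nonempty.
The support of $[V]$ is finite as well.
As $U$ is Lipschitz, we may take one-sided derivatives term by term, and so
\[
[T](\varphi)=[V](\varphi)+\sum_{k\in\bZ}\mu_k\rho^k\,[U](\varphi+k\theta).
\]
Choose $\varphi_0$ with $[U](\varphi_0)>0$.
Since $\theta/\pi$ is irrational, the set $I\coloneqq\{j\in\bZ:[U](\varphi_0+j\theta)>0\}$ is finite, and it contains $0$.
For large $l$ we have $[V](\varphi_0-l\theta)=0$ and $l+j\geq0$ for all $j\in I$.
For such $l$,
\[
[T](\varphi_0-l\theta)=\sum_{j\in I}\mu_{l+j}\,\rho^{l+j}\,[U](\varphi_0+j\theta)<0.\qedhere
\]
\end{proof}

\begin{thebibliography}{BDJK24}

\bibitem[BK08]{BK08}
E.~Bedford and K.~Kim, \emph{Linear recurrences in the degree sequences of monomial mappings}, Ergodic Theory Dynam. Systems \textbf{28} (2008), 1369--1375.

\bibitem[BDJ20]{BDJ20}
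J.~P. Bell, J.~Diller, and M.~Jonsson, \emph{A transcendental dynamical degree}, Acta Math. \textbf{225} (2020), 193--225.

\bibitem[BDJK24]{BDJK24}
J.~P. Bell, J.~Diller, M.~Jonsson, and H.~Krieger, \emph{Birational maps with transcendental dynamical degree}, Proc. Lond. Math. Soc. (3) \textbf{128} (2024).

\bibitem[BV99]{BV99}
M.~P. Bellon and C.-M. Viallet, \emph{Algebraic entropy}, Comm. Math. Phys. \textbf{204} (1999), 425--437.

\bibitem[BvS22]{BvS22}
J.~Blanc and I.~van Santen, \emph{Dynamical degrees of affine-triangular automorphisms of affine spaces}, Ergodic Theory Dynam. Systems \textbf{42} (2022), 3551--3592.

\bibitem[BM86]{BM86}
W.~D. Brownawell and D.~W. Masser, \emph{Vanishing sums in function fields}, Math. Proc. Cambridge Philos. Soc. \textbf{100} (1986), 427--434.

\bibitem[Can18]{Cantat18}
S.~Cantat, \emph{Automorphisms and dynamics: a list of open problems}, Proceedings of the International Congress of Mathematicians (Rio de Janeiro, 2018), Vol.~II, World Scientific, 2018.

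\bibitem[Dan20]{Dang20}
N.-B. Dang, \emph{Degrees of iterates of rational maps on normal projective varieties}, Proc. Lond. Math. Soc. (3) \textbf{121} (2020), 1268--1310.

\bibitem[DaF21]{DF21}
N.-B. Dang and C.~Favre, \emph{Spectral interpretations of dynamical degrees and applications}, Ann. of Math. (2) \textbf{194} (2021), 299--359.

\bibitem[DiF01]{DiF01}
J.~Diller and C.~Favre, \emph{Dynamics of bimeromorphic maps of surfaces}, Amer. J. Math. \textbf{123} (2001), 1135--1169.

\bibitem[Fav03]{Favre03}
C.~Favre, \emph{Les applications monomiales en deux dimensions}, Michigan Math. J. \textbf{51} (2003), 467--475.

\bibitem[FJ07]{FJ07}
C.~Favre and M.~Jonsson, \emph{Eigenvaluations}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{40} (2007), 309--349.

\bibitem[FJ11]{FJ11}
C.~Favre and M.~Jonsson, \emph{Dynamical compactifications of $\mathbf C^2$}, Ann. of Math. (2) \textbf{173} (2011), 211--248.

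\bibitem[FS95]{FS95}
J.~E. Forn{\ae}ss and N.~Sibony, \emph{Complex dynamics in higher dimension. II}, Modern methods in complex analysis, Ann. of Math. Stud., vol.~137, Princeton Univ. Press, 1995, pp.~135--182.

\bibitem[FM89]{FM89}
S.~Friedland and J.~Milnor, \emph{Dynamical properties of plane polynomial automorphisms}, Ergodic Theory Dynam. Systems \textbf{9} (1989), 67--99.

\bibitem[HP07]{HP07}
B.~Hasselblatt and J.~Propp, \emph{Degree-growth of monomial maps}, Ergodic Theory Dynam. Systems \textbf{27} (2007), 1375--1397.

\bibitem[Hec22]{Hecke22}
E.~Hecke, \emph{\"Uber analytische Funktionen und die Verteilung von Zahlen mod.\ eins}, Abh. Math. Sem. Univ. Hamburg \textbf{1} (1922), 54--76.

\bibitem[Hu26]{Hu26}
F.~Hu, \emph{Degree growth of rational and meromorphic self-maps}, preprint (2026), arXiv:2610.18094.

\bibitem[Kur08]{Kuroda08}
S.~Kuroda, \emph{A generalization of the Shestakov--Umirbaev inequality}, J. Math. Soc. Japan \textbf{60} (2008), 495--510.

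\bibitem[Mac36]{MacLane36}
S.~MacLane, \emph{A construction for absolute values in polynomial rings}, Trans. Amer. Math. Soc. \textbf{40} (1936), 363--395.

\bibitem[SU04]{SU04}
I.~P. Shestakov and U.~U. Umirbaev, \emph{Poisson brackets and two-generated subalgebras of rings of polynomials}, J. Amer. Math. Soc. \textbf{17} (2004), 181--196.

\bibitem[Sta80]{Stanley80}
R.~P. Stanley, \emph{Differentiably finite power series}, European J. Combin. \textbf{1} (1980), 175--188.

\bibitem[V\'en11]{Venereau11}
S.~V\'en\'ereau, \emph{A parachute for the degree of a polynomial in algebraically independent ones}, Math. Ann. \textbf{349} (2011), 589--597.

\end{thebibliography}

\end{document}
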